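\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\bK}{\mathbf K}
\newcommand{\eps}{\varepsilon}
\newcommand{\vhi}{\varphi}
\DeclareMathOperator{\Hdim}{dim_H}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\DI}{DI}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[Singular vectors in a power of a Cantor set]
{Hausdorff dimension of the set of singular vectors in a high power of a Cantor set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $K\subset\R$ be the middle-third Cantor set, or any other Ahlfors regular
set of dimension $0<c<1$. We prove that for all large $d$ the singular vectors
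in $K^d$ form a set of Hausdorff dimension $(d-1)c$, and that the totally
irrational ones form a set of strictly smaller dimension.
\end{abstract}
\maketitle

\section{Introduction}
Let $|\cdot|$ denote the sup norm. For $\eps>0$ let $\DI_d(\eps)$ be the set of
$x\in\R^d$ such that the system
$$|qx-p|\le\eps R^{-1/d},\qquad 1\le q\le R$$
has a solution $(q,p)\in\Z\times\Z^d$ for every sufficiently large $R$. The
elements of $$\Sing_d:=\bigcap_{\eps>0}\DI_d(\eps)$$ are the \emph{singular}
vectors. A vector is \emph{totally irrational} if it lies on no rational affine
hyperplane. A compact set $K\subset\R$ is \emph{$(c,B)$-regular} if it is the
support of a probability measure $\mu$ with
$$B^{-1}r^c\le\mu([x-r,x+r])\le Br^c\quad\text{for all }x\in K,\ 0<r\le1.$$
In this case $\Hdim K^d=dc$. The middle-third Cantor set $\mathcal C$ is regular
with $c=\log2/\log3$. Other examples are the missing digit sets and the sets of
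continued fractions over a finite alphabet of at least two letters.

Our main result is the following.
\begin{theorem}\label{thm:main}
Let $K$ be $(c,B)$-regular with $0<c<1$. Then for all sufficiently large $d$,
$$\Hdim(\Sing_d\cap K^d)=(d-1)c.$$
The same holds for $\DI_d(\eps)\cap K^d$ whenever $0<\eps\le\eps_0(c,B,d)$.
\end{theorem}

Cheung \cite{Ch2} and Cheung--Chevallier \cite{CC} showed that
$\Hdim\Sing_d=d^2/(d+1)$ for $d\ge2$, and the corresponding problem for matrices
was solved in \cite{KKLM} and \cite{DFSU}. The question for fractals was raised
by Bugeaud, Cheung and Chevallier \cite[Problem~6]{BCC}, who asked for the
dimension of $\Sing_2\cap\,\mathcal C^2$. Khalil \cite[Theorem~A]{Kh} proved an
upper bound for self-similar sets in any dimension. For $\mathcal C^d$ it reads
\begin{equation}\label{ieq:khalil}
  \Hdim(\Sing_d\cap\,\mathcal C^d)\le\frac{d^2c}{d+1}=(d-1)c+\frac{c}{d+1}.
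\end{equation}
He conjectured that his bound is sharp whenever the rational points are dense in
the fractal, as they are in $\mathcal C^d$. Aggarwal and Ghosh \cite{AG} obtained
bounds of this kind for packing dimension and with weights. To our knowledge the
exact Hausdorff dimension has not been determined for any power $\mathcal C^d$
with $d\ge2$. Theorem~\ref{thm:main} determines it for all but finitely many $d$,
and shows that Khalil's conjecture is false. It needs neither self-similarity nor
any arithmetic hypothesis on $K$.

The value $(d-1)c$ is already attained on the hyperplane $x_1=x_2$. Totally
irrational singular vectors in $\mathcal C^d$ exist by \cite{KMW}, and lower
bounds for their dimension were given by Schleischitz \cite{Sc} and Kim--Park
\cite{KP}. The bound in \cite{KP} shows that their codimension in $\mathcal C^d$
is less than $4c$. In $\R^d$ the totally irrational singular vectors have larger
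dimension than the rational hyperplanes. We show that in a high power of a Cantor
set the opposite is true, and Theorem~\ref{thm:main} will follow from this.

\begin{theorem}\label{thm:irr}
Given $0<c<1$ and $B\ge1$ there are $\eta>0$ and $d_0$ with the following
property. For each $d\ge d_0$ there is an $\eps_0>0$ such that, for any
$(c,B)$-regular sets $K_1,\dots,K_d$, the totally irrational points of
$\DI_d(\eps_0)\cap(K_1\times\dots\times K_d)$ form a set of Hausdorff dimension
at most $(d-1)c-\eta$.
\end{theorem}

The constant $d_0$ is effective but large. Our argument says nothing new for
$d=2$, where the problem remains open.

We use the correspondence of Dani \cite{Da} and height functions of the kind
introduced in \cite{EMM} and applied to singular vectors in \cite{KKLM} and
\cite{Kh}. The contraction rate of such a function, which leads to
(\ref{ieq:khalil}), is limited by just two kinds of excursions into the cusp:
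those caused by a short lattice vector and those caused by a short lattice
hyperplane. We show that these excursions must be paid for before they begin, by
looking back from each one over a time comparable to its length. The gain per
unit of time is independent of $d$, whereas the deficit in (\ref{ieq:khalil}) is
only $c/(d+1)$.

\textit{Outline.}
In \S\ref{S:Reg} we collect the facts we need about regular measures. In
\S\ref{S:Depth} we describe the trajectory of a lattice by piecewise linear depth
functions and reduce both theorems to a statement about these functions. The
height functions are constructed in \S\ref{S:Height}, and the estimate for
excursions is proved in \S\ref{S:Exc}. They are combined into a renewal
inequality in \S\ref{S:Upper}.

\section{Regular measures}\label{S:Reg}
This section contains two estimates that hold uniformly for all small pieces of a
regular set. We fix $0<c<1$ and $B\ge1$ for the rest of the paper. We write
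$X\ll Y$ or $X=O(Y)$ if $|X|\le CY$ for a constant $C$, and $X\asymp Y$ if
$X\ll Y\ll X$. In this section the constants depend only on $c$, $B$ and the
parameter $\kappa$ below.

\textbf{Cells and blow-ups.}
Let $K$ be $(c,B)$-regular with measure $\mu$. Note that $\mu(J)\le B|J|^c$ for
every interval $J$ of length $|J|$. For $0<r\le1$, an \emph{$r$-cell} is a class
of the equivalence relation on $K$ generated by $|x-y|\le r$. The partition into
$r$-cells becomes finer as $r$ decreases. A cell contains the $r$-neighbourhood
in $K$ of each of its points. If its diameter is $\ell\ge r$, it contains at
least $\ell/(5r)$ disjoint such neighbourhoods, so that
$B^{-1}r^c\ell/(5r)\le B\ell^c$. Hence every $r$-cell has diameter at most
$B_1r$, where $B_1=(5B^2)^{1/(1-c)}$, and has measure $\asymp r^c$.

Let $X$ be distributed according to $\mu$ conditioned on an $r$-cell, and let
$\bar X$ be the least point of the cell. We call the law $\nu$ of $(X-\bar X)/r$
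a \emph{blow-up}. It is supported in $[0,B_1]$, it satisfies $\nu(J)\ll|J|^c$ for
all intervals $J$, and $\nu([z-\rho,z+\rho])\gg\rho^c$ for $z$ in its support and
$\rho\le1$.

\textbf{Flattening.}
Put $\hat\nu(\xi)=\int e^{-2\pi i\xi\cdot z}\,d\nu(z)$. We recall Esseen's
inequality and its converse, both of which follow by testing against Fej\'er
kernels. If $\lambda$ is a probability measure on $\R$ and $J$ is an interval of
length $\rho$, then
\begin{equation}\label{ieq:esseen}
  \lambda(J)\ll\rho\int_{|\xi|\le1/\rho}|\hat\lambda|,
  \quad\text{and}\quad
  \rho\int_{|\xi|\le1/\rho}\hat\lambda\ll\lambda([-\rho,\rho])
  \ \text{ if }\hat\lambda\ge0.
\end{equation}

The next lemma is a case of the flattening theorems of Rossi--Shmerkin \cite{RS}
and Khalil (see \cite[Theorem~1.3]{BKS}). We include a short proof that gives the
uniformity we need.

\begin{lemma}\label{lem:flat}
For every $0<\kappa<1$ there is a positive integer $M$ such that every blow-up
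$\nu$ satisfies
$$\sum_{n\in\Z,\ |n|\le R}\ \sup_{[n,n+1]}|\hat\nu|^M\ll R^\kappa\qquad(R\ge1).$$
\end{lemma}
\begin{proof}
If $|\xi|\ge1$, the support of $\nu$ is covered by $O(|\xi|^c)$ intervals of
length $1/|\xi|$. So the set where $\xi z$ is within $\delta$ of a given residue
modulo one has measure $O(\delta^c)$, which is at most $1/2$ for a suitable fixed
$\delta$. It follows that there is a $0<\theta<1$, depending only on $c$ and $B$,
such that $|\hat\nu(\xi)|\le\theta$ for $|\xi|\ge1$. Let $m$ be even and put
$\rho=\theta^m$. By (\ref{ieq:esseen}), a signed sum of $m$ independent
variables, each distributed as some blow-up, lies in a given interval of length
$\rho$ with probability $O(\rho)$, uniformly in $m$.

Let $\nu$ come from an $r$-cell, let $X_1,\dots,X_m$ be independent random points
of this cell, and put $S=r^{-1}\sum(-1)^jX_j$. Define $S_n$ in the same way with
each $X_j$ replaced by the least point of its $r\rho^n$-cell, so that
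$|S-S_n|\le mB_1\rho^n$. Let $E_n$ be the event $|S_n|\le2mB_1\rho^n$. If
$|S|\le\rho^n$ then $E_1,\dots,E_n$ all occur. Given the $r\rho^n$-cells of the
$X_j$, the variable $\rho^{-n}(S-S_n)$ is a signed sum as above, and $E_{n+1}$
confines it to an interval of length $6mB_1\rho$. Therefore
$$\PP(|S|\le\rho^n)\le(Cm\rho)^n$$
with $C$ independent of $m$. Fix $m$ so large that $Cm\le\rho^{-\kappa}$. The law
of $S$ has Fourier transform $|\hat\nu|^m$, so (\ref{ieq:esseen}) gives
$\int_{-R}^R|\hat\nu|^m\ll R^\kappa$. Finally $|\hat\nu|\le1$ and
$|\hat\nu'|\ll1$, whence
$\sup_{[n,n+1]}|\hat\nu|^{m+1}\ll\int_n^{n+1}|\hat\nu|^m$. We take $M=m+1$.
\end{proof}

\begin{corollary}\label{cor:spread}
Let $z_1,\dots,z_M$ be independent, each distributed as a blow-up, and let
$|a_i|\ge1$. Then $\sum a_iz_i$ lies in a given interval of length $\rho$ with
probability $O(\rho^{1-\kappa})$.
\end{corollary}
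\begin{proof}
We may assume $\rho\le1$. For a blow-up $\nu$, Lemma~\ref{lem:flat} gives
$$\int_{|\xi|\le1/\rho}|\hat\nu(a_i\xi)|^M\,d\xi
  \ll|a_i|^{\kappa-1}\rho^{-\kappa}\le\rho^{-\kappa}.$$
Now apply (\ref{ieq:esseen}) and H\"older's inequality.
\end{proof}

\textbf{Choice of parameters.}
Put $\alpha=(1-c)/4$ and $\kappa=\min(c/32,\alpha)$, and take $M$ from
Lemma~\ref{lem:flat}. Let $L$ be the least even integer with $L\ge8(M+1)/c$, and
set
$$\eta_0=\frac{c\alpha}{80M},\qquad\eta=\frac{\eta_0}{8L}.$$
These numbers depend only on $c$ and $B$. From now on $d$ is assumed to be large
in terms of $c$ and $B$, and implied constants may also depend on $d$. Such
constants will never multiply a large parameter inside an exponent.

\section{Encoding via depth functions}\label{S:Depth}
In this section we attach piecewise linear functions to each point of
$\bK=K_1\times\dots\times K_d$ and restate the theorems in terms of them. The
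product measure on $\bK$ is again denoted by $\mu$.

\textbf{Lattices and cubes.}
Put $N=d+1$ and write the vectors of $\R^N$ as $v=(v_0,v')$ with
$v'=(v_1,\dots,v_d)$. Let
$$g_tv=(e^{dt/N}v_0,\,e^{-t/N}v'),\quad u_zv=(v_0+z\cdot v',\,v'),\quad
  \Lambda_t(x)=g_tu_x\Z^N.$$
For an integer $t\ge0$, a \emph{cube of generation $t$} is a product $Q$ of
$e^{-t}$-cells. It has diameter $O(e^{-t})$ and measure $\asymp e^{-cdt}$. Its
\emph{corner} $\bar x$ is the point whose coordinates are the least points of
these cells. For $x\in Q$ we have
\begin{equation}\label{eqn:renorm}
  g_{t+s}u_x=g_su_zg_tu_{\bar x},\qquad z=e^t(x-\bar x).
\end{equation}
Under the conditional measure $\mu(\,\cdot\,|Q)$ the coordinates of $z$ are
independent and are distributed as blow-ups.

\textbf{Depth.}
We give $\bigwedge^k\R^N$ the sup norm in the standard basis $e_J$,
$J\subset\{0,\dots,d\}$. We write $\omega=\omega^++\omega^-$, where $\omega^+$
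collects the terms $\omega_Je_J$ with $0\in J$. Thus
\begin{equation}\label{eqn:norm}
  |g_t\omega|=\max\left(e^{t-kt/N}|\omega^+|,\ e^{-kt/N}|\omega^-|\right).
\end{equation}
Let $\Lambda$ be a unimodular lattice. A \emph{subspace of $\Lambda$} is a linear
subspace $V$ spanned by lattice vectors. Its \emph{depth} is $f(V)=-\log|\omega|$,
where $\omega$ is the wedge product of a basis of $V\cap\Lambda$. The subspaces
$0$ and $\R^N$ have depth zero. We put $h(\Lambda)=\max_Vf(V)$. If $V$ is a
hyperplane, the coordinates of $\omega$ agree up to sign with those of a
primitive vector $y$ of the dual lattice $\Lambda^*$, and $|\omega^-|=|y_0|$.

We use two standard facts. First (see \cite[Lemma~5.6]{EMM}),
\begin{equation}\label{ieq:submod}
  f(V\cap W)+f(V+W)\ge f(V)+f(W)-O(1).
\end{equation}
Second, a ball of radius one contains $O(e^{h(\Lambda)})$ points of $\Lambda$, as
one sees from the successive minima. So any rectangular box $\Pi$ with sides
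$\rho_0,\dots,\rho_d$ satisfies
\begin{equation}\label{ieq:count}
  \#(\Lambda\cap\Pi)\ll e^{h(\Lambda)}\prod_i\max(1,\rho_i).
\end{equation}

For a rational subspace $V$ of dimension $1\le k\le d$, let $f_V(t,x)$ be the
depth of $g_tu_xV$ in $\Lambda_t(x)$, and let $h(t,x)=h(\Lambda_t(x))$. The use of
sup norms makes these functions piecewise linear in $t$, as in \cite{Ch1}; see
also \cite{SS}. By (\ref{eqn:norm}), $f_V(\cdot,x)$ has slope $k/N$ up to some
time in $[-\infty,\infty]$, and slope $-(N-k)/N$ afterwards. Up to and including
that time we say that $V$ is \emph{rising}. If $V$ rises forever then
$p_0+p'\cdot x=0$ for all $p\in V$. Hence $f_V(t,x)\to-\infty$ when $x$ is totally
irrational. By (\ref{eqn:renorm}), at any time up to $t$ the depths at two points
of the same cube of generation $t$ differ by $O(1)$.

\textbf{Reduction.}
We shall prove the following in \S\ref{S:Upper}.
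\begin{theorem}\label{thm:dyn}
For all sufficiently large $d$ there is an $H=H(c,B,d)$ such that the totally
irrational $x\in\bK$ with $h(t,x)\ge H$ for all large $t$ form a set of Hausdorff
dimension at most $(d-1)c-\eta$.
\end{theorem}

The lattice $\Lambda_t(x)^*$ consists of the vectors
$(e^{-dt/N}q,\,e^{t/N}(p-qx))$ with $(q,p)\in\Z^N$. If $x\in\DI_d(\eps)$, we take
$R=(\eps e^t)^{d/N}$ in the definition and find that
$h(t,x)\ge(d/N)\log(1/\eps)$ for all large $t$. So Theorem~\ref{thm:dyn} implies
Theorem~\ref{thm:irr}.

Each affine hyperplane meets $K^d$ in a Lipschitz graph over a subset of
$K^{d-1}$, which has dimension at most $(d-1)c$. There are countably many rational
hyperplanes, so the upper bound in Theorem~\ref{thm:main} follows. The points of
$K^d$ with $x_1=x_2$ form a set of dimension $(d-1)c$, and they are singular by
Dirichlet's theorem in dimension $d-1$. This gives the lower bound.

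\textbf{Small values.}
The following lemma is the product case of the transversality estimate in
\cite{Kh}.
\begin{lemma}\label{lem:small}
Let $0\ne\omega\in\bigwedge^k\R^N$ with $1\le k\le d$, and choose
$J\subset\{1,\dots,d\}$ with $|\omega_J|=|\omega^-|$. Suppose that the
coordinates of $z$ are independent, that each is either distributed as a blow-up
or equal to a constant in $[0,B_1]$, and that $j$ of those with index in $J$ are
of the first kind. Then
$$\PP\left(|(u_z\omega)^+|\le\rho|\omega|\right)\ll\rho^{cj}\qquad(\rho>0).$$
\end{lemma}
\begin{proof}
We may assume that $\rho$ is small. Since
$(u_z\omega)^+=\omega^++O(|\omega^-|)$, the event is empty unless
$|\omega_J|\gg|\omega|$. For $i\in J$, the coordinate of $u_z\omega$ with index
$\{0\}\cup J\setminus\{i\}$ is $\pm\omega_Jz_i$ plus a function of the $z_l$ with
$l\notin J$. Once these are given, each $z_i$ with $i\in J$ is confined to an
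interval of length $O(\rho)$.
\end{proof}

\begin{corollary}\label{cor:pair}
Let $p,q\in\Z^N$ be linearly independent, let $Q$ be a cube of generation $t$
with corner $\bar x$, and let $s\ge0$ and $R\ge1$. The conditional probability on
$Q$ that $g_{t+s}u_xp$ and $g_{t+s}u_xq$ both have norm at most $R$ is
$$\ll R^4\exp\left(2h(t,\bar x)+4s/N-2cs\right).$$
There is a pair of indices $J(p,q)$, depending only on $p$ and $q$, such that
this remains true when the $x_i$ with $i\notin J(p,q)$ are fixed arbitrarily.
\end{corollary}
\begin{proof}
Put $\omega=g_tu_{\bar x}(p\wedge q)$, so that $|\omega|\ge e^{-h(t,\bar x)}$.
The event implies $|(u_z\omega)^+|\le2R^2e^{-s+2s/N}$. Apply
Lemma~\ref{lem:small} with $j=2$, noting that $\omega^-$ is a multiple of
$p'\wedge q'$.
\end{proof}

\section{Height functions}\label{S:Height}
In this section we prove two contraction estimates. Let $T$ be a large integer.
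Implied constants and the letter $C$ are independent of $T$ in this section,
unless they carry the subscript $T$.

Let $\beta_1,\dots,\beta_d$ be positive numbers such that $k\mapsto1/\beta_k$
extends to a nonnegative concave function $w_k$ on $\{0,\dots,N\}$. For a
subspace $V$ of $\Lambda$ of dimension $1\le k\le d$ put
$$\pi(V)=\beta_k\left(f(V)-2Tk(N-k)\right),\qquad
  P(\Lambda)=\max\left(0,\max_V\pi(V)\right).$$
The first lemma is a form of the argument in \cite[\S5]{EMM}.

\begin{lemma}\label{lem:unique}
Let $g=g_Tu_z$ with $z\in[0,B_1]^d$. If $P(g\Lambda)=\pi(gV)$ and $T$ is large,
then $V$ is the unique deepest subspace of $\Lambda$ of its dimension.
\end{lemma}
\begin{proof}
The map $g$ changes each depth by at most $T+O(1)$. Suppose that $W\ne V$ has the
same dimension $k$ and that $f(W)\ge f(V)$. Then $V\cap W$ and $V+W$ have
dimensions $k-j$ and $k+j$ for some $j\ge1$, and (\ref{ieq:submod}) gives
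$$f(g(V\cap W))+f(g(V+W))\ge2f(gV)-2T-O(1).$$
Every subspace of $g\Lambda$ of dimension $0\le m\le N$ has depth at most
$w_mP(g\Lambda)+2Tm(N-m)$, with equality for $gV$. By concavity the left side is
therefore at most $2f(gV)-4Tj^2$, a contradiction.
\end{proof}

Let $V_k$ be a deepest subspace of $\Lambda$ of dimension $k$, let $\omega$ be
its $k$-vector, and put $\Delta_k=f(gV_k)-f(V_k)$. By Lemma~\ref{lem:unique},
\begin{equation}\label{ieq:step}
  e^{P(g\Lambda)}\le1+\sum_{k=1}^de^{\pi(V_k)+\beta_k\Delta_k}.
\end{equation}
If $P(g\Lambda)$ is attained in a given set of dimensions, only these need to be
included in the sum. With $X=\log(|\omega|/|(u_z\omega)^+|)$, formula
(\ref{eqn:norm}) gives
\begin{equation}\label{ieq:Delta}
  \Delta_k\le kT/N-T+\min(X,T)+O(1).
\end{equation}
Consequently, if $z$ is random and $\PP(X\ge y)\ll e^{-by}$ for all $y\ge0$, then
\begin{equation}\label{ieq:rate}
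  \EE\,e^{\beta_k\Delta_k}\ll
  T\exp\left(-T\min\left(\frac{\beta_k(N-k)}{N},\
                          b-\frac{\beta_kk}{N}\right)\right).
\end{equation}

\textbf{The main height function.}
For $c/2\le\gamma\le3c/2$ let $P_\gamma$ be the function $P$ associated with
$$\beta_k=\max\left(\sqrt N,\ \frac{\gamma N}{N-k}\right).$$
It is nondecreasing in $\gamma$, and
\begin{equation}\label{ieq:Ph}
  P_\gamma(\Lambda)\ge\sqrt N\,h(\Lambda)-O_T(1).
\end{equation}

\begin{lemma}\label{lem:drift}
Let the coordinates of $z$ be independent and distributed as blow-ups, and put
$\Lambda'=g_Tu_z\Lambda$. Let $E$ be the event that $P_\gamma(\Lambda')$ is not
attained at a line or a hyperplane. Then
$$\EE\left[e^{P_\gamma(\Lambda')}1_E\right]
  \le1+CTe^{-\gamma T}e^{P_\gamma(\Lambda)}.$$
If $\gamma\le c-N^{-1/2}$, the factor $1_E$ may be omitted.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:small} we may take $b=ck$ in (\ref{ieq:rate}). Since
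$\beta_k(N-k)/N\ge\gamma$, it suffices to check that $k(c-\beta_k/N)\ge\gamma$.
This amounts to the two inequalities
$$k(c-N^{-1/2})\ge\gamma\quad\text{and}\quad ck(N-k)\ge\gamma N.$$
For large $N$ they hold when $2\le k\le N-2$, because $\gamma\le3c/2$. If
$\gamma\le c-N^{-1/2}$ they hold for all $1\le k\le d$.
\end{proof}

\textbf{Freezing a few coordinates.}
Let $I\subset\{1,\dots,d\}$ have $M$ elements and let $A>0$. We call a nonzero
vector $w\in\R^N$ \emph{$(I,A)$-thin} if
$$|w|\le e^A\quad\text{and}\quad|w_i|\le e^{-A/(10M)}
  \ \text{ for all }i\in\{1,\dots,d\}\setminus I.$$
The next lemma says that, in the absence of thin vectors, the coordinates outside
$I$ already make a long stay in the cusp unlikely. A different height function
for fixed affine subspaces was constructed in \cite{SY}.

\begin{lemma}\label{lem:frozen}
If $T$ is large, there are $H_0$ and $A_0$ with the following property. Let $Q$
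be a cube of generation $t_*$ with corner $\bar x$, let $A\ge A_0$ and $m\ge0$,
and fix the coordinates $x_i$, $i\in I$, of a point of $Q$. Consider the event
that for every integer $t\in[t_*,t_*+m]$ we have $h(t,x)\ge H_0$ and
$\Lambda_t(x)$ has no $(I,A)$-thin vector. Its conditional probability is
$$\ll_T\exp\left(\tfrac12P_{c/2}(\Lambda_{t_*}(\bar x))+MA-cm/20\right).$$
\end{lemma}
\begin{proof}
Put $\gamma=c/4$ and let $P$ be associated with $\beta_k=\gamma N/(N-k)$, so that
$P\le\frac12P_{c/2}$. Let $b_a$ be the diagonal matrix of determinant one that
multiplies the coordinates in $I$ by $e^{-a+aM/N}$ and all the others by
$e^{aM/N}$. It commutes with $g_T$, and with $u_z$ whenever $z$ vanishes on $I$.
Let $\cA$ be the set of multiples of $T/2$ in $[0,A]$, and define
$$F(\Lambda)=\sum_{a\in\cA}\exp\left(P(b_a\Lambda)-\gamma a/4\right).$$
The map $b_a$ raises the depth of a $k$-dimensional subspace by at most
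$a(\min(k,M)-kM/N)\le aM(N-k)/N$. Hence
\begin{equation}\label{ieq:F}
  e^{P(\Lambda)}\le F(\Lambda)\ll e^{P(\Lambda)+MA}.
\end{equation}

Let $z$ vanish on $I$, and let its other coordinates be independent and
distributed as blow-ups. Suppose that $u_{z^*}\Lambda$ has no thin vector for
some $z^*$ in the support of $z$. We claim that
\begin{equation}\label{ieq:Fdrift}
  \EE\,F(g_Tu_z\Lambda)\le O_T(1)+CTe^{-\gamma T/4}F(\Lambda).
\end{equation}
We apply (\ref{ieq:step}) to each lattice $b_a\Lambda$, and estimate the term
that comes from a deepest subspace $V$ of $b_a\Lambda$ of dimension $k$, with
$k$-vector $\omega$.

If $k>M$, Lemma~\ref{lem:small} allows $b=c(k-M)$ in (\ref{ieq:rate}). Since
$(k-M)(N-k)\ge N/4$, we get $\EE\,e^{\beta_k\Delta_k}\ll Te^{-\gamma T}$.

Let $k\le M$, so that $\gamma\le\beta_k\le2\gamma<c$. Let $\tilde\omega$ be the
sum of the terms $\omega_Je_J$ with $J\not\subset I$, and suppose first that
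$|\tilde\omega|\ge e^{-T/2}|\omega|$. We have
$(u_z\omega)^+=(u_z\tilde\omega)^+$. Lemma~\ref{lem:small}, applied to
$\tilde\omega$ with some $J\not\subset I$, gives $\PP(X\ge T/2+y)\ll e^{-cy}$. By
(\ref{ieq:Delta}),
$$\EE\,e^{\beta_k\Delta_k}\ll e^{-\beta_kT(1/2-M/N)}\le e^{-\gamma T/4}.$$

Suppose next that $|\tilde\omega|<e^{-T/2}|\omega|$ and $a+T/2\in\cA$. Then
$b_{T/2}$ raises the depth of $V$ by at least $T/2-M^2T/N$, while
$\Delta_k\le MT/N+O(1)$. For large $N$ it follows that
$$\pi(V)+\beta_k\Delta_k-\frac{\gamma a}4\le
  P(b_{a+T/2}\Lambda)-\frac{\gamma(a+T/2)}4-\frac{\gamma T}4+O(1).$$
So this term is $O(e^{-\gamma T/4})$ times the next term of $F(\Lambda)$.

Finally, let $k\le M$ and let $a$ be the largest element of $\cA$. If
$\pi(V)\le\gamma a/4$, the term is $O_T(1)$. Otherwise $f(V)\ge a/8$, and
Minkowski's theorem gives a nonzero $w\in\Lambda$ with $|b_aw|\ll e^{-a/(8M)}$.
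Then $|w|\ll e^{a-a/(8M)}$, and $|w_i|\ll e^{-a/(8M)}$ for $i\notin I$. If $A_0$
is large, $u_{z^*}w$ is thin, contrary to our assumption. This proves
(\ref{ieq:Fdrift}).

We now work in the fibre of $Q$ over the fixed coordinates. Put $t_j=t_*+jT$, and
let $S_j$ be the union of those cubes of generation $t_j$ in the fibre that meet
the event. On each of them (\ref{eqn:renorm}) holds with $z$ vanishing on $I$,
provided we use a corner that keeps the fixed coordinates. Moreover
$F(\Lambda_{t_j}(x))$ varies there by a bounded factor. If $jT\le m$, it is at
least $\exp(\gamma H_0-O_T(1))$. Since $\gamma/4>c/20$, we can choose first $T$
and then $H_0$ so that (\ref{ieq:Fdrift}) gives
$$\int_{S_{j+1}}F(\Lambda_{t_{j+1}}(x))\le e^{-cT/20}\int_{S_j}F(\Lambda_{t_j}(x))
  \qquad(jT\le m).$$
The lemma follows by iteration, using $F\ge1$ and (\ref{ieq:F}).
\end{proof}

We fix $T$ so that Lemmas~\ref{lem:unique} and \ref{lem:frozen} apply, and so
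that $Te^{-\eta T/4}$ is smaller than a constant, depending only on $c$, $B$ and
$d$, that is specified in \S\ref{S:Upper}. We then fix $H_0$ and $A_0$. From now
on implied constants may depend on these choices.

\section{The cost of an excursion}\label{S:Exc}
In this section we treat lines and hyperplanes, which were left out of
Lemma~\ref{lem:drift}. Choose $H_1$ so that if $h(t,x)\ge H_1$ at one point of a
cube of generation $t$, then $h(t,\cdot)\ge H_0$ on the whole cube.

Let $k\in\{1,d\}$, and let $D\ge1$ and $\tau\ge LND$ be integers. We define
$E_k(\tau,D)$ to be the union of the cubes of generation $\tau$ that contain a
point $x$ such that
\begin{enumerate}
  \item some rational subspace $V$ of dimension $k$ is rising at time $\tau$,
        with $D\le f_V(\tau,x)<D+1$, and
  \item $h(t,x)\ge H_1$ for all integers $t\in[\tau-LND,\tau]$.
\end{enumerate}
Put $c_1=0$ and $c_d=c$.

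\begin{proposition}\label{prop:exc}
The set $E_k(\tau,D)$ is a union of sets $E_{k,s}$, $1\le s\le LND$, such that
for every cube $Q$ of generation $\tau-s$ with corner $\bar x$,
$$\mu(E_{k,s}\,|\,Q)\ll
  \exp\left(P_{c/2}(\Lambda_{\tau-s}(\bar x))-cs-(c_k+\eta_0)ND\right).$$
\end{proposition}

We write $\sigma=ND$. We may assume that $D$ is large, since otherwise we can
take $s=1$ and enlarge the implied constant. In each estimate below, $h$ stands
for the value of $h$ at the corner and generation of the cube on which we are
conditioning. By (\ref{ieq:Ph}), $4h\le P_{c/2}+O(1)$ there.

\subsection{Case $k=d$}
We use Poisson summation, which was applied to rational points near self-similar
sets in \cite{Yu} and \cite{CVY}. Here the lattice is arbitrary, so that many
Fourier coefficients may be large. When that happens we look further back in
time. Put
$$\ell=LD,\qquad t=\tau-\ell,\qquad Y=e^{d\ell/N-D},\qquad\delta=e^{-\ell/N-D}.$$
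Since $L\ge4$ and $N\ge4$, we have
\begin{equation}\label{eqn:Ydelta}
  Y\delta^d=e^{-\sigma},\qquad Y/\delta=e^\ell,\qquad
  1/\delta\le e^{\ell/2}\le Y.
\end{equation}
Let $Q$ be a cube of generation $t$ with corner $\bar x$, let
$\Lambda=\Lambda_t(\bar x)$, and let $\nu=\nu_1\times\dots\times\nu_d$ be the law
of $z=e^t(x-\bar x)$. The map $g_\ell u_z$ acts on the dual lattice by
$y\mapsto(e^{-d\ell/N}y_0,\,e^{\ell/N}(y'-y_0z))$. So for
$x\in Q\cap E_d(\tau,D)$ there is a $y\in\Lambda^*$ with
$$Y/e<y_0\le Y\quad\text{and}\quad|y'-y_0z|\le C_1\delta,$$
where $C_1$ is a constant. Fix a smooth function $\vhi\ge0$ supported in
$[1/4,2]$ with $\vhi\ge1$ on $[1/e,1]$. Fix also a Schwartz function $\psi\ge0$
on $\R^d$ with $\psi\ge1$ on $[-C_1,C_1]^d$ and with $\hat\psi$ supported in
$[-1,1]^d$. Put
$$\Phi(y)=\vhi(y_0/Y)\int\psi\left(\frac{y'-y_0z}{\delta}\right)d\nu(z).$$
Then
\begin{equation}\label{ieq:poisson}
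  \mu(E_d(\tau,D)\,|\,Q)\le\sum_{y\in\Lambda^*}\Phi(y)
                          =\sum_{v\in\Lambda}\hat\Phi(v),
\end{equation}
where
\begin{align*}
  \hat\Phi(v)&=e^{-\sigma}\hat\psi(\delta v')
                 \int\hat\vhi\left(Y(v_0+z\cdot v')\right)d\nu(z)\\
             &=e^{-\sigma}\hat\psi(\delta v')
                 \int\vhi(r)e^{-2\pi irYv_0}\,\hat\nu(rYv')\,dr.
\end{align*}
Only the vectors with $|v'|\le1/\delta$ contribute. If in addition
$|v_0|>2dB_1/\delta$, the first expression gives
$\hat\Phi(v)\ll e^{-\sigma}|v|^{-N-1}$. By (\ref{ieq:count}) these vectors
contribute $O(e^{h-\sigma})$ in total.

We call one of the remaining vectors \emph{resonant} if
$|\hat\nu(rYv')|\ge e^{-\sigma}$ for some $r\in[1/4,2]$. By the second expression
and (\ref{ieq:count}), the nonresonant ones contribute
$$\ll e^{-2\sigma}e^h\delta^{-N}=e^{h+\ell-\sigma}.$$
We call the cube $Q$ \emph{resonant} if it has two linearly independent resonant
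vectors.

\textbf{Nonresonant cubes.}
Here the resonant vectors lie on a line. There are $O(e^h/\delta)$ of them, and
each contributes $O(e^{-\sigma})$ to (\ref{ieq:poisson}). Therefore
$$\mu(E_d(\tau,D)\,|\,Q)\ll e^{h+\ell-\sigma}\le e^{h-c\ell-(c+\eta_0)\sigma},$$
provided $2L\le(1-c-\eta_0)N$. This is the required bound with $s=\ell$.

\textbf{Resonant cubes.}
Put $m=N\ell/2$, and let $Q'$ be a cube of generation $t-m$ with corner
$\bar x'$. We estimate the conditional probability on $Q'$ of lying in a resonant
cube of generation $t$. For such a point $x$ there are linearly independent
$p,q\in\Z^N$ whose images in $\Lambda_t(\bar x)$ are resonant, where $\bar x$ is
the corner of that cube. There are $O(1)$ possibilities for the pair $J=J(p,q)$
of Corollary~\ref{cor:pair}. We fix $J$, and we fix the coordinates $x_i$ with
$i\notin J$. These determine the measures $\nu_i$ with $i\notin J$.

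Let $\Xi$ be the set of $n\in\Z^d$ such that $|n|\le2e^\ell+1$ and
$$\prod_{i\notin J}\ \sup_{[n_i,n_i+1]}|\hat\nu_i|\ge e^{-\sigma}.$$
Raising this inequality to the power $M$ and summing over $n$, we find from
Lemma~\ref{lem:flat} that
$$\#\Xi\ll\exp(2\ell+M\sigma+\kappa N\ell).$$
If $v=g_tu_{\bar x}p$ is resonant, then $rYv'$ is within distance one of some
$n\in\Xi$, so $v'$ is within $4/Y$ of $\R n$. The vector $w=g_{t-m}u_{\bar x'}p$
satisfies $w'=e^{\ell/2}v'$ and $|w|\ll e^{\ell/2}/\delta$. By
(\ref{eqn:Ydelta}), $w$ has norm $O(e^\ell)$ and lies within $O(1)$ of the span
of $e_0$ and $(0,n)$. By (\ref{ieq:count}), both $p$ and $q$ therefore belong to
a set of $O(e^{h+2\ell}\#\Xi)$ integer vectors. This set does not depend on the
$x_i$ with $i\in J$.

The images of $p$ and $q$ in $\Lambda_t(x)$ have norm $O(e^{\ell/2})$. For given
$p$ and $q$ with $J(p,q)=J$, this has probability $O(e^{2h+4\ell-2cm})$ by
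Corollary~\ref{cor:pair}. Summing over the pairs and integrating over the fixed
coordinates, we obtain the bound
$$O\left(\exp(4h+12\ell+2M\sigma+2\kappa N\ell-2cm)\right).$$
By the choice of $L$ and $\kappa$, for large $N$ we have
$$13\ell+(2M+2)\sigma+2\kappa N\ell
  \le\left(\frac18+\frac14+\frac1{16}\right)cN\ell<cm.$$
The probability is thus $O(\exp(4h-c(m+\ell)-(c+\eta_0)\sigma))$. This is the
required bound with $s=m+\ell\le LND$.

\subsection{Case $k=1$}
For a primitive $p\in\Z^N$, let $R_p(t)$ be the union of the cubes of generation
$t$ that contain a point for which the line $\R p$ is rising at time $t$. These
sets decrease with $t$, and
\begin{equation}\label{ieq:slab}
  |p_0+p'\cdot x|\ll e^{-t}|p'|\qquad(x\in R_p(t)).
\end{equation}
Considering a largest coordinate of $p'$, we see that for every cube $Q$ of
generation $t\le\tau$,
\begin{equation}\label{ieq:lock}
  \mu(R_p(\tau)\,|\,Q)\ll e^{-c(\tau-t)}.
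\end{equation}
Each point of $E_1(\tau,D)$ lies in $R_p(\tau)$ for a primitive $p$ with
$|p'|\asymp e^{(\tau-\sigma)/N}$. For such $p$ we have
\begin{equation}\label{eqn:size}
  |g_tu_xp|\asymp e^{(\tau-\sigma-t)/N}\qquad(x\in R_p(t)).
\end{equation}
We call an index $1\le i\le d$ \emph{large} if $|p_i|\ge e^{-\alpha\sigma}|p'|$.

\textbf{At least $M$ large indices.}
We condition on a cube of generation $\tau-\sigma$. By (\ref{eqn:size}) and
(\ref{ieq:count}), there are $O(e^h)$ vectors $p$ for which $R_p(\tau)$ meets
this cube. For each of them we fix all but $M$ coordinates with large index.
Then (\ref{ieq:slab}) and Corollary~\ref{cor:spread} show that $R_p(\tau)$ has
conditional probability
$$\ll e^{-(1-\alpha)(1-\kappa)\sigma}\le e^{-(c+2\alpha)\sigma}.$$
This gives the required bound with $s=\sigma$.

\textbf{Fewer than $M$ large indices.}
There are $O(1)$ sets $I$ with $M$ elements, so we may fix one and assume that it
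contains all the large indices. For a cube of generation
$t\in[\tau-3\sigma,\tau]$ with corner $\bar x$, consider the integer vectors
whose image $w$ in $\Lambda_t(\bar x)$ satisfies
\begin{equation}\label{ieq:box}
  |w|\ll e^{2D}\quad\text{and}\quad|w_i|\ll1\ \text{ for }i\notin I\cup\{0\}.
\end{equation}
By (\ref{ieq:count}) their number is $O(e^{h+2(M+1)D})$. If the cube meets
$R_p(\tau)$ then $p$ is one of them, by (\ref{eqn:size}) and because
$\alpha N\ge2$. Put
$$m=\lfloor\alpha\sigma/2\rfloor,\qquad t_*=\tau-\sigma-2m,\qquad A=\alpha D/4.$$
We call a cube of generation $t_*+m$ \emph{thin} if it contains a point $x^*$
such that $\Lambda_t(x^*)$ has an $(I,A)$-thin vector for some integer
$t\in[t_*,t_*+m]$.

First consider the points whose cube of generation $t_*+m$ is not thin. We
condition on a cube $Q$ of generation $t_*$ with corner $\bar x$, and fix $p$.
Let $U$ be the union of the cubes of generation $t_*+m$ in $Q$ that are not thin
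and that meet $E_1(\tau,D)\cap R_p(\tau)$. Every $x\in U$ belongs to the event in
Lemma~\ref{lem:frozen}. It also lies in $R_p(t_*+m)$. Since
$|p_i|\le e^{-m}|p'|$ for $i\notin I\cup\{0\}$, it follows from
(\ref{ieq:slab}) that
$$\Big|p_0+\sum_{i\in I}p_ix_i+\sum_{i\notin I\cup\{0\}}p_i\bar x_i\Big|
  \ll e^{-t_*-m}|p'|.$$
This condition involves only the $x_i$ with $i\in I$, and it has conditional
probability $O(e^{-cm})$. By Lemma~\ref{lem:frozen} and Fubini's theorem,
$$\mu(U\,|\,Q)\ll
  \exp\left(\tfrac12P_{c/2}(\Lambda_{t_*}(\bar x))+MA-cm/20-cm\right).$$
We apply (\ref{ieq:lock}) in each cube of $U$ and sum over $p$. With
$s=\tau-t_*$, the points under consideration have conditional probability
$$\ll\exp\left(P_{c/2}(\Lambda_{t_*}(\bar x))+(3M+2)D-cs-cm/20\right).$$
Since $cm/20\ge2\eta_0\sigma-O(1)$, this is the required bound when $N$ is large.

Now consider a point $x\in R_p(\tau)$ whose cube of generation $t_*+m$ is thin.
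Let $x^*$ and $t$ be as in the definition, and let $q\in\Z^N$ be the preimage of
the thin vector. By (\ref{eqn:size}),
$$|g_tu_{x^*}p|\gg e^{m/N}\gg e^{2A}.$$
As $D$ is large and $p$ is primitive, $p$ and $q$ are linearly independent. Their
images at time $t$ have norm $O(e^{2D})$ throughout the cube of generation $t$
that contains $x$ and $x^*$.

Put $m'=\lfloor NA/(10M)\rfloor$ and condition on a cube of generation
$t-m'\ge\tau-3\sigma$. Going back from time $t$ to time $t-m'$ expands vectors by
a factor of at most $e^{A/(10M)}$. So at this generation $q$ satisfies
(\ref{ieq:box}), as does $p$. For each of the $O(e^{2h+4(M+1)D})$ pairs $(p,q)$,
Corollary~\ref{cor:pair} shows that the relevant cubes of generation $t$ have
total conditional measure $O(e^{2h+12D-2cm'})$. We apply (\ref{ieq:lock}) in each
of them. With $s=\tau-t+m'$, the points associated with the time $t$ have
conditional probability
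$$\ll\exp\left(4h+(4M+16)D-cs-cm'\right).$$
Since $cm'=2\eta_0\sigma+O(1)$, this is again the required bound when $N$ is
large. Different values of $t$ give different values of $s$, and $s\le3\sigma$
in all cases. This completes the proof of Proposition~\ref{prop:exc}. \qed

\section{Upper bound calculation}\label{S:Upper}
In this section we prove Theorem~\ref{thm:dyn}. We assume $N^{-1/2}\le\eta/4$,
and we let $H$ be large in terms of the constants chosen so far.

For an integer $t_0\ge0$, let $X(t_0)$ be the set of totally irrational
$x\in\bK$ with $h(t,x)\ge H$ for all $t\ge t_0$. Consider the inequality
\begin{equation}\label{ieq:shallow}
  f_V(t,x)\le\frac{t}{4LN}\quad\text{for all rational lines and hyperplanes }V.
\end{equation}
Let $X'(t_0)$ be the set of points of $X(t_0)$ that satisfy (\ref{ieq:shallow})
for all $t\ge t_0$. Let $X''(t_0)$ be the set of those that violate it for
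arbitrarily large $t$. The set in Theorem~\ref{thm:dyn} is the countable union of
the sets $X'(t_0)$ and $X''(t_0)$, so we may treat each of them separately.

Let $E$ be one of these sets, and let $S_t$ be the union of the cubes of
generation $t$ that meet $E$. For a value of $\gamma$ to be specified, put
$$Z_t=\int_{S_t}\exp P_\gamma(\Lambda_t(x))\,d\mu(x).$$
Let $Z_t^*$ be the part of this integral over the points at which $P_\gamma$ is
not attained at a line or a hyperplane. If $t-T\ge t_0$, then $P_\gamma$ is at
least $H-O(1)$ at time $t-T$ on $S_{t-T}$. We apply Lemma~\ref{lem:drift} in each
cube of $S_{t-T}$ and obtain
$$Z_t^*\le\left(C_2Te^{-\gamma T}+O(e^{-H})\right)Z_{t-T},$$
where $C_2$ depends only on $c$, $B$ and $d$. The condition on $T$ postponed from
\S\ref{S:Height} is $C_2Te^{-\eta T/4}\le1/4$. For large $H$ it gives
\begin{equation}\label{ieq:middle}
  Z_t^*\le\tfrac12e^{-(\gamma-\eta/4)T}Z_{t-T}.
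\end{equation}
If $\gamma\le c-N^{-1/2}$, the same holds with $Z_t$ on the left. Also, since
$P_{c/2}\le P_\gamma$, Proposition~\ref{prop:exc} gives
\begin{equation}\label{ieq:ends}
  \mu(S_\tau\cap E_k(\tau,D))\ll
  \sum_{s=1}^{LND}e^{-cs-(c_k+\eta_0)ND}Z_{\tau-s}.
\end{equation}

\subsection{Case $E=X'(t_0)$}
Take $\gamma=c+2\eta$. We show that $e^{(c+\eta)t}Z_t$ is bounded.

Let $t$ be large in terms of $t_0$ and $\bK$. Suppose that $x\in S_t$ and that
$P_\gamma(\Lambda_t(x))$ is attained at the image of a rational subspace $V$ of
dimension $k\in\{1,d\}$. Then $\beta_kf_V(t,x)\ge H-O(1)$, and in particular
$f_V(t,x)>0$. The depths at time zero are bounded above on $\bK$, so $V$ is
rising at time zero. Let $\tau$ be the last integer up to $t$ at which $V$ is
rising, and put $D=\lfloor f_V(\tau,x)\rfloor$. Then
\begin{equation}\label{ieq:fall}
  0<f_V(t,x)\le D+3-\frac{(N-k)(t-\tau)}{N}.
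\end{equation}
Hence $t-\tau\le N(D+3)$, and $D\ge D_0$ for some $D_0$ that tends to infinity
with $H$. Since $D$ exceeds $\tau$ by at most a constant depending on $\bK$, the
time $\tau$ is large when $t$ is. The point $x$ shares its cube of generation $t$
with a point of $X'(t_0)$. Therefore $D\le\tau/(4LN)+O(1)$, so that
$\tau-LND\ge t_0$, and $h(\cdot,x)\ge H-O(1)\ge H_1$ on $[t_0,t]$. We conclude
that $x\in S_\tau\cap E_k(\tau,D)$.

We have $\beta_1=\sqrt N$ and $\beta_d=\gamma N$. In both cases
(\ref{ieq:fall}) gives
$$P_\gamma(\Lambda_t(x))\le(c_k+2\eta+N^{-1/2})ND-\gamma(t-\tau)+O(1).$$
We combine this with (\ref{ieq:ends}), using $cs\ge\gamma s-2\eta LND$ and
$2\eta(L+1)+N^{-1/2}\le\eta_0/2$. The result is
$$Z_t-Z_t^*\ll\sum_{D\ge D_0}e^{-\eta_0ND/2}
  \sum_{\tau,s}e^{-\gamma(t-\tau+s)}Z_{\tau-s}.$$
The inner sum has $O(D^2)$ terms, each with $0\le\tau-s<t$, and the implied
constant does not depend on $H$, $t_0$ or $\bK$. Put $W_t=e^{(c+\eta)t}Z_t$. If
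$H$ is large enough, the last inequality and (\ref{ieq:middle}) give
$$W_t\le\tfrac12W_{t-T}+\tfrac12\max_{0\le t'<t}W_{t'}$$
for all large $t$. Thus $W_t$ is bounded.

Since $\mu(S_t)\le Z_t$, the set $E$ is covered by at most a constant times
$e^{(cd-c-\eta)t}$ cubes of diameter $O(e^{-t})$. Hence
$\Hdim E\le(d-1)c-\eta$.

\subsection{Case $E=X''(t_0)$}
Take $\gamma=c-N^{-1/2}$. In this case we allow the implied constants to depend
on $t_0$ and $\bK$. Iterating (\ref{ieq:middle}) with $Z_t$ on the left, we get
\begin{equation}\label{ieq:base}
  Z_t\ll e^{-(c-\eta/2)t}.
\end{equation}

Let $x\in E$. For a rational line or hyperplane $V$, the function
$$t\mapsto f_V(t,x)-\frac{t}{4LN}$$
increases while $V$ is rising and decreases afterwards. It tends to $-\infty$,
because $x$ is totally irrational. Since (\ref{ieq:shallow}) fails at arbitrarily
large times, infinitely many of these functions take a positive value at a
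positive time. On a bounded interval of time only finitely many subspaces have
nonnegative depth. So there are subspaces $V$ for which the first zero of this
function is arbitrarily large, and $V$ is rising at that zero. Taking integer
parts, we see that for infinitely many $\tau$,
$$x\in S_\tau\cap E_k(\tau,D)\quad\text{with }k\in\{1,d\}\text{ and }
  ND=\frac{\tau}{4L}+O(1).$$
For such $D$ we have $\eta_0ND=2\eta\tau+O(1)$. By (\ref{ieq:ends}) and
(\ref{ieq:base}),
$$\mu(S_\tau\cap E_k(\tau,D))\ll\tau e^{-(c+3\eta/2)\tau}\ll e^{-(c+\eta)\tau}.$$
The set on the left is a union of cubes of generation $\tau$, and for each $\tau$
there are $O(1)$ choices of $k$ and $D$. Thus there are families of
$O(e^{(cd-c-\eta)\tau})$ cubes of generation $\tau$ such that each point of $E$
is covered by infinitely many of the families. For any $\lambda>(d-1)c-\eta$, the
sum of the $\lambda$th powers of the diameters of all these cubes converges.
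Hence $\Hdim E\le(d-1)c-\eta$.

This proves Theorem~\ref{thm:dyn}, and with it Theorems~\ref{thm:main} and
\ref{thm:irr}. \qed

\begin{thebibliography}{KKLM}
\bibitem[AG]{AG} G.~Aggarwal and A.~Ghosh, On the packing dimension of weighted
singular matrices on fractals, Adv. Math. \textbf{493} (2026), 110931.

\bibitem[BKS]{BKS} S.~Baker, O.~Khalil and T.~Sahlsten, Fourier decay from
$L^2$-flattening, arXiv:2407.16699.

\bibitem[BCC]{BCC} Y.~Bugeaud, Y.~Cheung and N.~Chevallier, Hausdorff dimension
and uniform exponents in dimension two, Math. Proc. Cambridge Philos. Soc.
\textbf{167} (2019), 249--284.

\bibitem[Ch1]{Ch1} Y.~Cheung, Hausdorff dimension of the set of points on
divergent trajectories of a homogeneous flow on a product space, Ergodic Theory
Dynam. Systems \textbf{27} (2007), 65--85.

\bibitem[Ch2]{Ch2} Y.~Cheung, Hausdorff dimension of the set of singular pairs,
Ann. of Math. \textbf{173} (2011), 127--167.

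\bibitem[CC]{CC} Y.~Cheung and N.~Chevallier, Hausdorff dimension of singular
vectors, Duke Math. J. \textbf{165} (2016), 2273--2329.

\bibitem[CVY]{CVY} S.~Chow, P.~Varj\'u and H.~Yu, Counting rationals and
diophantine approximation in missing-digit Cantor sets, arXiv:2402.18395.

\bibitem[Da]{Da} S.~G.~Dani, Divergent trajectories of flows on homogeneous
spaces and Diophantine approximation, J. Reine Angew. Math. \textbf{359} (1985),
55--89.

\bibitem[DFSU]{DFSU} T.~Das, L.~Fishman, D.~Simmons and M.~Urba\'nski, A
variational principle in the parametric geometry of numbers, Adv. Math.
\textbf{437} (2024), 109435.

\bibitem[EMM]{EMM} A.~Eskin, G.~Margulis and S.~Mozes, Upper bounds and
asymptotics in a quantitative version of the Oppenheim conjecture, Ann. of Math.
\textbf{147} (1998), 93--141.

\bibitem[KKLM]{KKLM} S.~Kadyrov, D.~Kleinbock, E.~Lindenstrauss and G.~Margulis,
Singular systems of linear forms and non-escape of mass in the space of lattices,
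J. Anal. Math. \textbf{133} (2017), 253--277.

\bibitem[Kh]{Kh} O.~Khalil, Singular vectors on fractals and projections of
self-similar measures, Geom. Funct. Anal. \textbf{30} (2020), 482--535.

\bibitem[KP]{KP} T.~Kim and J.~Park, Weighted singular vectors in common-base
self-similar sets, arXiv:2608.15845.

\bibitem[KMW]{KMW} D.~Kleinbock, N.~Moshchevitin and B.~Weiss, Singular vectors
on manifolds and fractals, Israel J. Math. \textbf{245} (2021), 589--613.

\bibitem[RS]{RS} E.~Rossi and P.~Shmerkin, On measures that improve $L^q$
dimension under convolution, Rev. Mat. Iberoam. \textbf{36} (2020), 2217--2236.

\bibitem[Sc]{Sc} J.~Schleischitz, Metric results on inhomogeneously singular
vectors, arXiv:2201.01527.

\bibitem[SS]{SS} W.~M.~Schmidt and L.~Summerer, Parametric geometry of numbers
and applications, Acta Arith. \textbf{140} (2009), 67--91.

\bibitem[SY]{SY} N.~Shah and P.~Yang, An upper bound of the Hausdorff dimension
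of singular vectors on affine subspaces, Trans. Amer. Math. Soc. Ser. B
\textbf{11} (2024); arXiv:2311.05834.

\bibitem[Yu]{Yu} H.~Yu, Rational points near self-similar sets,
arXiv:2101.05910.
\end{thebibliography}

\end{document}
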